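# The Ciliberto–van der Geer conjecture on Andreotti–Mayer loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_{g,k}\subset\mathcal A_g$ be the locus where the singular set of the theta divisor has dimension at least $k$. For $1\le k\le g-4$ we prove that a component of $N_{g,k}$ whose very general member has endomorphism ring $\mathbb Z$ has codimension at least $\binom{k+2}{2}$, with equality only for the Jacobian locus. This settles the remaining cases of a conjecture of Ciliberto and van der Geer. The same method proves the conjecture of Grushevsky and Salvati Manni on the codimension of the vanishing locus of odd theta gradients.

## 1. Introduction

We work over $\mathbb C$. Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties $(A,\Theta)$ of dimension $g$, and put
$$N_{g,k}=\{(A,\Theta):\dim\operatorname{Sing}\Theta\ge k\}.$$
Let $\mathcal J_g$ and $\mathcal H_g$ be the closures of the loci of Jacobians and of hyperelliptic Jacobians. Andreotti and Mayer [AM] proved that they are components of $N_{g,g-4}$ and $N_{g,g-3}$.

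Call a closed irreducible subvariety $Z\subset\mathcal A_g$ *End-generic* if it contains a point with $\operatorname{End}A=\mathbb Z$. The same then holds at a very general point of $Z$.

**Conjecture** (Ciliberto–van der Geer [CG1], [CG2, Conjecture 1.1]). For $1\le k\le g-3$, every End-generic component of $N_{g,k}$ has codimension at least $\binom{k+2}2$. Equality holds only for $\mathcal H_g$ with $k=g-3$ and for $\mathcal J_g$ with $k=g-4$.

### Previous results

Mumford [Mu2] proved that $\operatorname{codim}N_{g,1}\ge2$. Ciliberto and van der Geer proved the lower bound $k+2$, and $k+3$ for $k>g/3$ [CG1]. They later proved the conjecture for $k=1$ ([CG2] and its corrigendum).

In 2026, Meng–Popa [MP] and Huang–Jiang [HJ], using [Ch], proved that $\dim\operatorname{Sing}\Theta=g-3$ characterizes hyperelliptic Jacobians. This gives the case $k=g-3$.

For $2\le k\le g-4$, the best general bounds I know of are the linear ones above. For $k=2$, Grushevsky and Hulek proposed improving the bound from 4 to 5 as an intermediate conjecture [GH].

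### New results

**Theorem A.** Let $1\le k\le g-4$, and let $Z\subset N_{g,k}$ be End-generic. Then
$$\operatorname{codim}Z\ge\binom{k+2}2,$$
and equality holds if and only if $k=g-4$ and $Z=\mathcal J_g$.

The cases $k\ge2$ are new. In particular, $\mathcal J_g$ is the only End-generic subvariety of $N_{g,g-4}$ of dimension at least $3g-3$. Together with [MP] or [HJ], which our proofs do not use, Theorem A gives the whole conjecture.

The main new tool concerns Mumford's partial compactification $\mathcal A_g'=\mathcal A_g\sqcup\partial_g$. Its boundary divisor $\partial_g$ parametrizes degenerations of toric rank one, that is, triples $(B,\Xi,b)$ with $(B,\Xi)\in\mathcal A_{g-1}$ and $b\in B$. Write $\overline Z$ for the closure of $Z$ in $\mathcal A_g'$.

**Theorem B.** Let $g\ge3$, and let $Z\subset\mathcal A_g$ be End-generic.

1. If $\dim Z\ge2g-1$, then $\overline Z$ meets $\partial_g$.
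2. If $\dim Z\ge3g-3$, then $\overline Z$ contains a point $(B,\Xi,b)$ with $\operatorname{End}B=\mathbb Z$.

For a second application, let $I^{(g)}\subset\mathcal A_g$ be the locus where the theta divisor is singular at an odd two-torsion point. The following statement is Conjecture 1 of [GSM]. It was known for $g\le5$; see [GH], where that case is credited to Casalaina-Martin and Friedman and is reproved.

**Theorem C.** For every $g\ge3$, the locus $I^{(g)}$ has pure codimension $g$.

### Method and credit

Our starting point is the idea of Bernatska and Leykin [BL]. On the discriminant, the heat equations of the sigma function reduce to those of one genus less, and the function becomes a combination of two translates of the sigma function of that genus. For theta functions the corresponding formula is the classical expression $\theta(z)+x\,\theta(z+b)$ [Fa, Mu2]. We use it as an induction step from $(g,k)$ to $(g-1,k-1)$.

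This formula, and the tangency loci of Section 4, were applied to $N_{g,1}$ in [CG2]. The obstacle to an induction is that a given family might have only degenerations of higher toric rank. Theorem B removes this obstacle.

Our use of the Ax–Schanuel theorem is modelled on [KU] and [GMST]. The latter proves that Hodge-generic subvarieties of dimension at least $g$ are noncompact. The localization of products of Hodge classes at the boundary goes back to [vdG, EG]. The tangent space argument in Section 5 is a boundary version of that of [AM].

## 2. Proof of Theorem B

For a semi-abelian scheme $G$ over a smooth variety, let $\mathbb E_G$ be the dual of its Lie algebra, and put $\lambda_i=c_i(\mathbb E_G)$. Chow groups have rational coefficients.

### 2.1. Transversality

**Lemma 1.** An End-generic $Z$ with $\dim Z\ge2g-1$ is Hodge-generic.

*Proof.* Let $\mathfrak g$ be the complexified Lie algebra of the Hodge group of a very general $A\in Z$. Since $\operatorname{End}A=\mathbb Z$, it is semisimple and acts irreducibly on $H=H_1(A,\mathbb C)$. The variety $Z$ lies in a special subvariety of dimension $\dim\mathfrak g^{-1,1}$. So it suffices to show that $\dim\mathfrak g^{-1,1}\le2g-2$ when $\mathfrak g\ne\mathfrak{sp}(H)$.

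Decompose $\mathfrak g=\bigoplus_{i=1}^m\mathfrak g_i$ into simple factors, and write $H=\bigotimes H_i$ accordingly. The Hodge cocharacter has two weights on $H$, so it has a nonzero component in exactly one $\mathfrak g_i$. By minimality of the Hodge group, it has a nonzero component in each $\mathbb Q$-simple factor. Hence the $\mathfrak g_i$ are Galois conjugate, and the $H_i$ have a common dimension $a$. If $m\ge2$, then $\dim\mathfrak g^{-1,1}\le a^2/4\le g/2$.

If $m=1$, then $\mathfrak g$ is classical and $H$ is minuscule, by the Satake–Deligne classification [De1, §1.3]. Apart from the standard representation of $\mathfrak{sp}_{2g}$, the symplectic possibilities are:

- $\bigwedge^r\mathbb C^{2r}$ for $\mathfrak{sl}_{2r}$, with $r\ge3$ odd;
- the spin or half-spin representation of $\mathfrak{so}_n$, with $n\ge11$ and $n\equiv3,4,5\pmod 8$.

The numbers of positive roots are $r(2r-1)$ and $\lfloor(n-1)^2/4\rfloor$. The corresponding values of $2g$ are $\binom{2r}r$ and $2^{\lfloor(n-1)/2\rfloor}$. In each case there are at most $2g-2$ positive roots, and their number bounds $\dim\mathfrak g^{-1,1}$. ∎

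Fix $r\in\{2,3\}$ and put $N=g+(g-1)+\dots+(g-r+1)$. Thus $N=2g-1$ or $N=3g-3$. Let $Z$ be Hodge-generic of dimension $n\ge N$, and let $\widetilde Z$ be a smooth local branch of its preimage in the Siegel space $\mathbb H_g$.

**Lemma 2.** The $N$ forms $d\tau_{ij}$ with $j\le r$ and $i\ge j$ are linearly independent on $\widetilde Z$ at some point.

*Proof.* We use the following case of Ax–Schanuel [MPT, Theorem 1.1]. If a component of the intersection of the preimage of $Z$ with an algebraic subvariety of $\mathbb H_g$ has more than the expected dimension, then its image lies in a proper weakly special subvariety.

Suppose the lemma fails. Fix the $N$ coordinates at their values at a Hodge-generic point of $\widetilde Z$. The resulting affine subspace has codimension $N$, and it meets $\widetilde Z$ at that point in dimension greater than $n-N\ge0$. We obtain a proper weakly special subvariety of positive dimension through a Hodge-generic point. This is impossible, because $\mathrm{PSp}_{2g}$ is simple. ∎

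### 2.2. Nonvanishing

Take a smooth projective toroidal compactification of a fine level cover of $\mathcal A_g$. Let $X$ be a resolution of the closure of a component of the preimage of $Z$, chosen so that the boundary has simple normal crossings. It carries a semi-abelian scheme [FC].

**Proposition 3.** On $X$ we have $\lambda_g\lambda_{g-1}\cdots\lambda_{g-r+1}\neq0$.

*Proof.* Let $c_j$ be the Chern forms of the Hodge metric on the interior $X^\circ$, and let $\eta$ be a Kähler form on $X$. Polynomials in the $c_j$ are integrable and represent, as currents, the corresponding polynomials in the $\lambda_j$ ([Mu1, Theorems 1.4 and 3.1]; see also [Ko, §5]). It therefore suffices to show that
$$\Psi=c_g\wedge\dots\wedge c_{g-r+1}\wedge\eta^{n-N}$$
is nonnegative on $X^\circ$ and positive somewhere.

The $c_j$ come from $\mathrm{Sp}_{2g}(\mathbb R)$-invariant forms on $\mathbb H_g$, so we compute at $\tau=i\cdot1_g$. The Hodge metric has matrix $\operatorname{Im}\tau$, which gives
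$$\sum_j c_j=\det(1+R),\qquad R=\tfrac{i}{8\pi}\,d\tau\wedge d\bar\tau .$$
For symmetric matrices $P,Q$ of one-forms, cyclic permutation gives $\operatorname{tr}(PQ)^m=-\operatorname{tr}(QP)^m$. Transposition gives $\operatorname{tr}(PQ)^m=(-1)^m\operatorname{tr}(QP)^m$. Hence $\operatorname{tr}R^m=0$ for even $m>0$. It follows that
$$\det(1+R)=\det(1-R)^{-1}=\int_{\mathbb C^g}\exp(v^tR\,\bar v)\,d\mu(v),$$
where $\mu$ is the standard complex Gaussian measure. Thus
$$c_j=\frac1{j!}\int\omega_v^{\,j}\,d\mu(v),\qquad \omega_v=\frac i{8\pi}\sum_a(d\tau\,v)_a\wedge\overline{(d\tau\,v)_a}.$$
Each $\omega_v$ is a semipositive $(1,1)$-form. So $\Psi$ is a positive multiple of the average of the nonnegative forms
$$\omega_{v_1}^{g}\wedge\dots\wedge\omega_{v_r}^{g-r+1}\wedge\eta^{n-N}.\tag{1}$$

View tangent vectors to $\mathbb H_g$ as symmetric matrices $\xi$. By Lemma 2, at a general point of $\widetilde Z$ there is an $r$-dimensional subspace $U\subset\mathbb C^g$ such that $\xi\mapsto\xi|_U$ has rank $N$ on $T\widetilde Z$. The symplectic group acts on tangent spaces by congruences, and the stabilizer of $i\cdot1_g$ acts through $\mathrm U(g)$. So we may move the point to $i\cdot1_g$ and $U$ to $\langle e_1,\dots,e_r\rangle$.

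For $v_j=e_j$, the form (1) is a sum of nonnegative terms. One of them is a positive multiple of
$$\prod_{j\le r,\ a\ge j}(i\,d\tau_{aj}\wedge d\bar\tau_{aj})\wedge\eta^{n-N}>0.$$
By continuity in the $v_j$, the average is positive at this point. ∎

### 2.3. Localization

We use the following standard facts. Alterations are taken smooth and projective. Pullback by an alteration is injective on rational Chow groups.

**(F1)** The top Chern class of the Hodge bundle of an abelian scheme over a smooth quasi-projective base vanishes [vdG].

**(F2)** An abelian variety over the function field of a projective variety extends to a semi-abelian scheme after an alteration [De2].

**(F3)** Over a normal base, homomorphisms between the generic fibres of semi-abelian schemes extend. A subtorus of the generic fibre extends to a closed subtorus [FC, I.2.7 and I.2.9].

Suppose that the generic fibre of a semi-abelian scheme $G$ has toric rank $t$. After an alteration, its torus splits and its abelian quotient extends to a semi-abelian scheme $G'$. There is then an exact sequence
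$$0\to\mathbb E_{G'}\to\mathbb E_G\to\mathcal O^{\,t}\to0.\tag{2}$$
Indeed, (F3) gives a split subtorus $T$ and a map of vector bundles $\operatorname{Lie}G/\operatorname{Lie}T\to\operatorname{Lie}G'$. This map is an isomorphism in codimension one, by uniqueness of semi-abelian models over discrete valuation rings. Hence it is an isomorphism.

**Lemma 4.** Let $G$ be a semi-abelian scheme of relative dimension $h$ over a smooth projective variety $W$, with abelian geometric generic fibre $B$.

1. We have $\lambda_h=\sum m_i[W_i]$, where $G$ has positive toric rank at the generic point of each subvariety $W_i$.
2. We have $\lambda_h^2=0$.
3. If $\lambda_h\lambda_{h-1}\ne0$, then some fibre has toric rank exactly one, and $\operatorname{End}B=\mathbb Z$.

*Proof.* Part 1 follows from (F1) and the localization sequence. By the exact sequence (2), $\lambda_h$ vanishes on every $W_i$, and $\lambda_{h-1}$ vanishes on those of toric rank at least two. This proves part 2 and the first assertion of part 3.

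Suppose that $B$ is isogenous to $B_1\times B_2$, with both factors nonzero. After an alteration, (F2) and (F3) give $\mathbb E_G\cong\mathbb E_{G_1}\oplus\mathbb E_{G_2}$. Each term in the Whitney expansion of $\lambda_h\lambda_{h-1}$ contains the square of the top Chern class of a summand. So the product vanishes by part 2.

Under the hypothesis of part 3, $B$ is therefore simple, and $\operatorname{End}B\otimes\mathbb Q$ is a division algebra. After an alteration, it acts unitally on the rational character group of the toric part of every fibre, by (F3). One of these groups is one-dimensional, so the algebra is $\mathbb Q$. ∎

*Proof of Theorem B.* By Lemma 1, $Z$ is Hodge-generic. The first assertion follows from Proposition 3 with $r=2$ and Lemma 4(3).

For the second, Proposition 3 gives $\lambda_g\lambda_{g-1}\lambda_{g-2}\neq0$ on $X$. By Lemma 4(1), the class $\lambda_{g-1}\lambda_{g-2}$ is nonzero on an alteration of some subvariety $W_i$ of the boundary. By the sequence (2), the generic toric rank on $W_i$ is one, and the abelian part $G'$ has $\lambda_{g-1}\lambda_{g-2}\ne0$. Now apply Lemma 4(3) to $G'$, with $h=g-1$. A very general point of $W_i$ gives the required point of $\overline Z$. ∎

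## 3. The degenerate theta function

From now on $h=g-1$ and $\mathbf e(u)=\exp(2\pi iu)$. Write a period matrix of genus $g$ as
$$\Omega=\begin{pmatrix}t&b^t\\ b&\tau\end{pmatrix},\qquad q=\mathbf e(t).$$
Then $s=(q,b,\tau)$ are local orbifold coordinates on $\mathcal A_g'$, and $\partial_g$ is given by $q=0$ [Mu2]. In particular, each component of $\overline Z\cap\partial_g$ has the same codimension in $\partial_g$ as $Z$ has in $\mathcal A_g$.

Let $\theta(z)=\theta(\tau,z)$ be the Riemann theta function of $(B,\Xi)$. For $(w,z)\in\mathbb C\times\mathbb C^h$, put $x=\mathbf e(w+t/2)$ and $y=\mathbf e(-w+t/2)$, so that $xy=q$. The theta function of $\Omega$ is
$$F=\sum_{n\in\mathbb Z}x^{n(n+1)/2}\,y^{n(n-1)/2}\,\theta(z+nb).\tag{3}$$
It is holomorphic in $(x,y,z,b,\tau)$ for small $|xy|$, and it is invariant under $(x,y,z)\mapsto(y,x,-z)$. On $y=0$ it equals
$$F_0(x,z)=\theta(z)+x\,\theta(z+b).$$

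For $q\ne0$, the singular locus of the theta divisor is given by
$$F=\nabla_zF=(x\partial_x-y\partial_y)F=0.\tag{4}$$
On $y=0$, these equations define
$$S_b=\{(x,z):\ \theta(z)=x\,\theta(z+b)=0,\ \ \nabla\theta(z)+x\nabla\theta(z+b)=0\}.$$

**Lemma 5.** Let $k\ge1$, and let $s_\nu\to s_0=(0,b,\tau)$ be a sequence representing simple abelian varieties $A_\nu\in N_{g,k}$.

1. After passing to a subsequence, there are points $(x_\nu,z_\nu)$, at which $\operatorname{Sing}\Theta_\nu$ has dimension at least $k$, converging to a point with $x\ne0$. At the limit, $S_b$ has dimension at least $k$.
2. The set $S_b$ also has dimension at least $k$ at some point with $x=0$.

*Proof.* Write points of $A_\nu$ as $\alpha+\Omega_\nu\beta$, with $\alpha,\beta\in\mathbb R^g/\mathbb Z^g$. Let $Y_\nu\subset\operatorname{Sing}\Theta_\nu$ be a component of dimension at least $k$.

The character $\beta_1:A_\nu\to\mathbb R/\mathbb Z$ is surjective on $Y_\nu$. Otherwise it would lift to a pluriharmonic function on the compact variety $Y_\nu$, and so be constant there. It would then vanish on the abelian subvariety generated by $Y_\nu-Y_\nu$, which is all of $A_\nu$.

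Choose a point of $Y_\nu$ with $\beta_1=-\frac12$ and with the other real coordinates in $[0,1]$. Then $z_\nu$, $x_\nu$ and $x_\nu^{-1}$ are bounded, and $y_\nu\to0$. If we choose $\beta_1=0$ instead, then $z_\nu$ is bounded and $x_\nu,y_\nu\to0$.

In both cases pass to a limit, and apply upper semicontinuity of local fibre dimension to the map from the analytic set (4) to $(xy,b,\tau)$. In the second case, the symmetry of $F$ allows us to choose the branch $y=0$. ∎

Put $V=\operatorname{Lie}B$, and let $\gamma:\Xi_{\rm sm}\to\mathbb P(V^*)$ be the Gauss map. Define
$$T_b=\{z\in B:\ z,\ z+b\in\Xi_{\rm sm},\ \gamma(z)=\gamma(z+b)\}.$$

**Corollary 6.** Let $k\ge1$, let $Z\subset N_{g,k}$ be End-generic, and let $(B,\Xi,b)\in\overline Z$. Then $\dim\operatorname{Sing}\Xi\ge k-1$, and at least one of the following holds:

- **(a)** $\dim T_b\ge k$;
- **(b)** $\dim\big(\operatorname{Sing}\Xi\cap(\operatorname{Sing}\Xi-b)\big)\ge k-1$.

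*Proof.* Simple abelian varieties are dense in $Z$ for the classical topology, so Lemma 5 applies. The section $x=0$ of $S_b$ is the preimage of $\operatorname{Sing}\Xi$, which gives the first assertion.

At a point of $S_b$ with $x\ne0$ there are two possibilities. Either both gradients are nonzero, so that $z\in T_b$ and $z$ determines $x$. Or both vanish, and $x$ is arbitrary. ∎

## 4. Two estimates on a simple abelian variety

In this section $(B,\Xi)$ is simple of dimension $h$, and $M\subset B$ is an irreducible subvariety.

**Lemma 7.** The Gauss map has finite fibres. If $\dim T_b\ge k$ for general $b\in M$, then $\operatorname{codim}M\ge k+1$. If equality holds, then for general $b\in M$ the set $\gamma(T_b)$ contains a dense open subset of $\mathbb P(L)$, where $L\subset V^*$ is the conormal space of $M$ at $b$.

*Proof.* A nonzero invariant one-form would vanish on any curve in a fibre of $\gamma$. This is impossible, since every curve generates $B$.

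Choose a component $I$ of $\{(b,z):b\in M,\ z\in T_b\}$ that dominates $M$ with fibres of dimension at least $k$. At a general point of $I$, the map to $M$ is a submersion. A tangent vector $(\dot b,\dot z)$ there satisfies
$$\nabla\theta(z)\cdot\dot z=0,\qquad\nabla\theta(z+b)\cdot(\dot z+\dot b)=0.$$
The two gradients are nonzero and proportional, so $\nabla\theta(z)\cdot\dot b=0$. Thus $\gamma$ maps a subset of $T_b$ of dimension at least $k$ into $\mathbb P(L)$, with finite fibres. Both assertions follow. ∎

**Lemma 8.** Let $2\le k\le h-2$, and let $\Sigma\subset B$ be closed. Suppose that $\dim(\Sigma\cap(\Sigma-b))\ge k-1$ for general $b\in M$.

1. If $\dim\Sigma=k-1$, then $M$ is a point.
2. If $\dim\Sigma=k$, then $\dim M\le2$.

*Proof.* If $\dim(\Sigma\cap(\Sigma-b))=\dim\Sigma$, then $b$ translates one component of $\Sigma$ onto another. Proper subvarieties of $B$ have finite stabilizers, so there are only finitely many such $b$. This proves part 1. In part 2 it allows us to assume that the general intersection has dimension exactly $k-1$.

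We use Ax's theorem [Ax] in the following form. Let $Y$ be an irreducible subvariety of the simple abelian variety $B$, and let $U\subset V$ be a linear subspace. Then every positive-dimensional component of $\exp^{-1}(Y)\cap(z+U)$ has dimension $\dim Y+\dim U-h$. Applied to the fibres of the local projection $Y\to V/U$, this gives
$$\dim(T_zY+U)=\min(h,\ \dim Y+\dim U)\quad\text{for general }z\in Y.\tag{5}$$

Choose a component $I$ of $\{(z,z+b)\in\Sigma\times\Sigma:b\in M\}$ that dominates $M$ with fibres of dimension $k-1$. Take a general point $(z,z+b)$ of $I$. Let $Y\subset B$ be the first projection of the component of the fibre through this point, and let $U$ be the tangent space of $M$ at $b$.

Let $U_1,U_2\subset V$ be the images of the tangent space of $I$ under the two projections. Each has dimension at most $k$ and contains $T_zY$. Also $U\subset U_1+U_2$. Hence
$$\dim(T_zY+U)\le\dim(U_1+U_2)\le k+1<h.$$
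By (5), we get $k-1+\dim M\le k+1$. ∎

## 5. The Jacobian case

In this section $C$ is a very general curve of genus $h\ge5$, and $k=h-3=g-4$. Identify $(B,\Xi)$ with $(\operatorname{Pic}^{h-1}C,W_{h-1})$. A smooth point of $\Xi$ is an effective divisor $D$ with $h^0(D)=1$, and $\gamma(D)$ is the differential, unique up to scale, that vanishes on $D$.

We use the following classical facts [ACGH, AM, Gr].

- The Jacobian $B$ is simple, and $C$ has gonality at least four.
- For a base-point-free pencil $G$ we have $h^0(K-2G)=0$, by the Gieseker–Petri theorem.
- The locus $\operatorname{Sing}\Xi$ is irreducible of dimension $h-4=k-1$.
- The Hessians of $\theta$ along $\operatorname{Sing}\Xi$ span the space of quadrics through the canonical curve. This space has dimension $\binom{h-2}2=\binom{k+1}2$.

**Lemma 9.** Let $L\subset H^0(K)$ have codimension two. Its fixed divisor has degree at most two. The moving part of its general member is reduced, and monodromy acts on its points as the full symmetric group.

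*Proof.* A fixed subdivisor of degree three would move in a pencil, by Riemann–Roch.

Suppose the map $C\to\mathbb P^{h-3}$ given by $L$ is not birational onto its image. The image is then rational, because $B$ is simple, and it has degree at least $h-3\ge2$. This gives a base-point-free pencil $G$ with $h^0(K-2G)>0$, a contradiction. So the map is birational, and the uniform position lemma [ACGH, III.1] applies. ∎

**Proposition 10.** Let $M\subset B$ be an irreducible surface with $\dim T_b\ge k$ for general $b\in M$. Then $M=C-C$.

*Proof.* Fix a general $b\in M$. Let $L$ be the conormal space of $M$ at $b$, and let $\Phi$ be its fixed divisor. For general $\omega\in L$ write
$$\operatorname{div}\omega=\Phi+P_1+\dots+P_n,\qquad n\ge2h-4.$$
By Lemma 7, there are effective divisors $D_1,D_2\le\operatorname{div}\omega$ with $D_2-D_1\sim b$. Thus
$$b\sim\Phi_2-\Phi_1+\sum a_iP_i,\qquad 0\le\Phi_1,\Phi_2\le\Phi,\quad a_i\in\{0,\pm1\}.\tag{6}$$

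There are finitely many choices of $(\Phi_1,\Phi_2,a_1,\dots,a_n)$. The variety of ordered tuples $(\omega,P_1,\dots,P_n)$, with $\omega$ general, is irreducible by Lemma 9. So one relation (6) holds on this whole variety.

Interchanging $P_i$ and $P_j$ gives $(a_i-a_j)(P_i-P_j)\sim0$. Since $C$ is not hyperelliptic, all the $a_i$ are equal. Taking degrees gives $|na_1|\le2$, so they are all zero. Since $\deg\Phi\le2$, we conclude that $b\sim\Phi_2-\Phi_1$ lies in $C-C$. ∎

**Proposition 11.** Let $P,Q\in C$ be general, and put $b=P-Q$. Suppose that $Z\subset N_{g,g-4}$ is End-generic, that $\dim Z\ge3g-3$, and that $(B,\Xi,b)\in\overline Z$. Then $Z=\mathcal J_g$.

*Proof.* The point $s_0=(0,b,\tau)$ also lies on $\overline{\mathcal J_g}$, since it represents the nodal curve obtained by identifying $P$ and $Q$ [Fa, Chapter III]. We construct a germ of a manifold of dimension $3g-3$ at $s_0$ that contains both $\overline Z$ and $\overline{\mathcal J_g}$.

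By Lemma 8(1), alternative (b) of Corollary 6 fails for general $P,Q$. So $\dim T_b\ge k$.

*Step 1: $T_b$ is irreducible of dimension $k$.* Let $z=D_1\in T_b$ and $z+b=D_2$, so that $D_1+P\sim D_2+Q$.

Suppose these two divisors are different. Then Riemann–Roch gives an effective $E'\sim K-D_1-P$. The canonical divisors $D_1+P+E'$ and $D_2+Q+E'$ are different, which contradicts $\gamma(D_1)=\gamma(D_2)$.

Hence $D_1=E+Q$ and $D_2=E+P$, with $E$ effective of degree $h-2$, and $\omega=\gamma(z)$ vanishes on $E+P+Q$. Put $L=H^0(K-P-Q)$. Then $T_b$ is the image of the open subset, defined by $h^0(E+P)=h^0(E+Q)=1$, of
$$\{(\omega,E)\in\mathbb P(L)\times C^{(h-2)}:\ E\le\operatorname{div}\omega-P-Q\}.$$
This variety is finite over $\mathbb P(L)=\mathbb P^k$, and each of its points is a limit of points over general $\omega$. It is irreducible by Lemma 9.

*Step 2: the Hessian has rank four.* Let $T^\circ\subset T_b$ be the dense open subset where $\operatorname{div}\gamma(z)$ is reduced. Let $Y$ be the part of $S_b$ over $T^\circ$. The complement $Y'$ of $Y$ in $S_b\cap\{x\ne0\}$ is a closed analytic subset of $\mathbb C^*\times\mathbb C^h$, of dimension at most $k-1$.

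The divisor $\Xi\cdot(\Xi-b)$ on $\Xi$ contains
$$V_1=W_{h-2}+Q\quad\text{and}\quad V_2=K-P-W_{h-2}.$$
For $z=E+Q\in T^\circ$, write $\operatorname{div}\gamma(z)=E+E'+P+Q$. Since $h^0(E)=h^0(E')=1$, both $V_i$ are smooth at $z$. Their conormal spaces are the planes $H^0(K-E)$ and $H^0(K-E')$. These planes are different, because their intersection is $H^0(K-E-E')\cong H^0(P+Q)$, of dimension one.

Each $V_i$ has class $[\Xi]^2/2$, so $\Xi\cdot(\Xi-b)=V_1+V_2$. Therefore the restriction of $\theta(\cdot+b)$ to $\Xi$ has a Hessian of rank two at $z$.

At $(x,z)\in Y$, the Hessian of $F_0$ is the bordered matrix
$$\begin{pmatrix}0&\nabla\theta(z+b)^t\\ \nabla\theta(z+b)&H\end{pmatrix},\qquad H=\nabla^2\theta(z)+x\nabla^2\theta(z+b).$$
Its rank is $2+\operatorname{rank}(H|_{T_z\Xi})$. The form $H|_{T_z\Xi}$ is the Hessian of $F_0(x,\cdot)|_\Xi=x\,\theta(\cdot+b)|_\Xi$. So the rank is $4=g-k$.

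*Step 3: the locus where the singularities persist.* For $x\ne0$, regard $F$ as a function of $(x,z)$ and of the parameter $s$, by putting $y=q/x$. Near a point $p\in Y$, the Morse lemma with parameters gives fibre coordinates in which
$$F=u_1^2+\dots+u_4^2+f(v,s),\qquad v\in\mathbb C^k,$$
with $p$ at $u=v=0$. In this neighbourhood, the singular locus of the fibre over $s$ has dimension at least $k$ somewhere if and only if $f(\cdot,s)\equiv0$.

This condition defines an analytic germ $\mathcal S_p$ at $s_0$. By the identity theorem, the germ is locally constant in $p$. It is also invariant under the lattice action
$$(x,z)\mapsto(x\,\mathbf e(b\cdot m),\ z+m'+\tau m),\qquad m,m'\in\mathbb Z^h,$$
because this action multiplies $F$ by a unit. The quotient of $Y$ by the lattice is $T^\circ$, which is connected. Hence $\mathcal S=\mathcal S_p$ does not depend on $p$.

*Step 4: $\mathcal S$ lies in a manifold of dimension $3g-3$.* For each $p=(x,z)\in Y$, the function $f(0,s)$ vanishes on $\mathcal S$. Its differential at $s_0$ is $d_sF(p)$, because $p$ is a critical point in the fibre.

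By the heat equation in genus $h$, the $b$- and $\tau$-components of this differential are, up to fixed nonzero constants,
$$\big(x\nabla\theta(z+b),\ \ \nabla^2\theta(z)+x\nabla^2\theta(z+b)\big)\in V^*\oplus\operatorname{Sym}^2V^*.\tag{7}$$
Let $\Lambda$ be the span of the vectors (7). Its projection to $V^*$ is $L$, of dimension $k+1$.

By Lemma 5(2), $S_b$ has a local component of dimension at least $k$ that meets $x=0$. Both $Y'$ and $S_b\cap\{x=0\}$ have dimension at most $k-1$, so $Y$ is dense in this component. Hence the closure of $Y$ contains $(0,z)$ for all $z$ in a nonempty classical open subset of $\operatorname{Sing}\Xi$.

Taking limits in (7), we get $(0,\nabla^2\theta(z))\in\Lambda$ for these $z$. Since $\operatorname{Sing}\Xi$ is irreducible, these Hessians span a space of dimension $\binom{k+1}2$. Thus
$$\dim\Lambda\ge(k+1)+\binom{k+1}2=\binom{g-2}2.$$
So $\binom{g-2}2$ functions with independent differentials vanish on $\mathcal S$. They define a manifold of dimension $\binom{g+1}2-\binom{g-2}2=3g-3$.

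*Step 5: every local branch of $\overline Z$ at $s_0$ lies in $\mathcal S$.* Suppose not. Choose points $s_\nu\to s_0$ on the branch, outside $\mathcal S$, that represent simple abelian varieties. Lemma 5(1) gives points $p_\nu\to p$, with $x(p)\neq0$, lying on components $Y_\nu$ of the singular loci of dimension at least $k$.

Since $\dim Y'\le k-1$, there are a linear map $\pi:\mathbb C^g\to\mathbb C^{k-1}$ and a small ball about $p$ whose boundary sphere does not meet $Y'\cap\pi^{-1}(\pi(p))$. The analytic set $Y_\nu\cap\pi^{-1}(\pi(p_\nu))$ has positive dimension at $p_\nu$, so it meets the sphere.

A subsequence of these intersection points converges to a point $p'\in S_b$ on the sphere with $\pi(p')=\pi(p)$. Thus $p'\in Y$. Step 3, applied at $p'$, gives $s_\nu\in\mathcal S$ for large $\nu$ in the subsequence. This is a contradiction.

Step 5 applies equally to $\mathcal J_g$. By dimension, a branch of $\overline Z$ and a branch of $\overline{\mathcal J_g}$ both equal the manifold of Step 4. Hence $Z=\mathcal J_g$. ∎

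## 6. Proof of Theorem A

The locus $\mathcal J_g\subset N_{g,g-4}$ has codimension $\binom{g-2}2$. So we must show that
$$\operatorname{codim}Z\le\binom{k+2}2$$
implies $k=g-4$ and $Z=\mathcal J_g$. For $k=1$ this is the main theorem of [CG2], with its corrigendum. We argue by induction on $g$, and assume $k\ge2$. Then $h\ge5$ and $k\le h-3$.

Since $k\le g-4$, we have $\dim Z\ge3g-3$. By Theorem B, some component $\Delta$ of $\overline Z\cap\partial_g$ has End-generic image $Z'\subset\mathcal A_h$. Take a very general $(B,\Xi)\in Z'$; it is simple. Let $M\subset B$ be a component of $\{b:(B,\Xi,b)\in\Delta\}$. Then
$$\operatorname{codim}Z'+\operatorname{codim}_BM=\operatorname{codim}Z\le\binom{k+1}2+(k+1).\tag{8}$$

Corollary 6 gives $Z'\subset N_{h,k-1}$, where $1\le k-1\le h-4$. The induction hypothesis and (8) therefore give:

> $(*)$ We have $\operatorname{codim}_BM\le k+1$. If equality holds, then $k=g-4$ and $Z'=\mathcal J_h$.

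Conditions (a) and (b) of Corollary 6 are constructible in $b$. So one of them holds for general $b\in M$.

We first exclude (b). Suppose it holds, and put $\ell=\dim\operatorname{Sing}\Xi\ge k-1$.

- **Case $\ell=k-1$.** By Lemma 8(1), $M$ is a point. But $(*)$ gives $\dim M\ge h-k-1\ge2$.
- **Case $\ell\ge k$ and $k\le h-4$.** Here $Z'\subset N_{h,k}$. The induction hypothesis for $(h,k)$ and (8) force $M=B$, $k=h-4$ and $Z'=\mathcal J_h$. So $\ell=k$, and Lemma 8(2) gives $\dim M\le2$, a contradiction.
- **Case $\ell\ge k$ and $k=h-3$.** The divisor $\Xi$ is irreducible, hence normal by [EL], so $\ell=k$. Lemma 8(2) gives $\operatorname{codim}_BM\ge h-2=k+1$. By $(*)$ we get $Z'=\mathcal J_h$. Then $\ell=h-4$, a contradiction.

Hence (a) holds, and Lemma 7 gives $\operatorname{codim}_BM\ge k+1$. By $(*)$, we have $k=g-4$, the variety $B$ is the Jacobian of a very general curve $C$, and $M$ is a surface. Proposition 10 gives $M=C-C$. Proposition 11 then gives $Z=\mathcal J_g$. ∎

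## 7. Proof of Theorem C

Locally, $I^{(g)}$ is a finite union of sets defined by $g$ equations, so its components have codimension at most $g$. We argue by induction on $g$, the cases $g\le5$ being known. Suppose that $g\ge6$ and that some component $Z$ has codimension at most $g-1$.

**The closure $\overline Z$ meets $\partial_g$.** If $Z$ is End-generic, this is Theorem B(1). Otherwise let $A\in Z$ be very general.

If every Rosati-symmetric endomorphism of $A$ is scalar, then $A$ has an antisymmetric endomorphism whose square is a negative scalar. Its eigenspaces $V_\pm\subset\operatorname{Lie}A$ satisfy $TZ\subset V_+\otimes V_-$. This gives $\dim Z\le g^2/4$, which is too small.

So $A$ has a nonscalar symmetric endomorphism. Its eigenspaces $V_i$ satisfy $TZ\subset\bigoplus\operatorname{Sym}^2V_i$. The codimension bound forces equality, with exactly two eigenspaces, of dimensions $1$ and $g-1$. The two eigenvalues have different multiplicities, so they are rational. Thus $Z$ is a component of a Hecke translate of $\mathcal A_1\times\mathcal A_{g-1}$. Degenerating the elliptic factor gives a point of $\overline Z\cap\partial_g$.

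**The boundary of $Z$ has codimension at least $g$ in $\partial_g$.** Let $(B,\Xi,b)\in\overline Z$. Approach this point by period matrices whose theta divisor is singular at $\alpha+\Omega\beta$, for a fixed odd half-integral characteristic with $\beta_1\in\{0,-\frac12\}$. By parity, the multiplicity at that point is at least three. Write $\alpha=(\alpha_1,\alpha')$ and $\beta=(\beta_1,\beta')$, and put $m=\alpha'+\tau\beta'$.

Suppose $\beta_1=-\frac12$. In the limit, $F_0$ has multiplicity at least three at a point $(x,m-b/2)$ with $x\ne0$. The equations $\partial_xF_0=\nabla_z\partial_xF_0=0$ give $m+b/2\in\operatorname{Sing}\Xi$. The union of the loci $\operatorname{Sing}\Xi$ has codimension $h+1=g$ in the universal abelian variety over $\mathcal A_h$ ([CG1]; see [CG2, §3]). So these triples lie in a subset of codimension $g$ in $\partial_g$.

Suppose $\beta_1=0$. Then $m$ is odd, and in the limit $\nabla\theta(m)=0$. So $(B,\Xi)\in I^{(h)}$. Put $a_n=\mathbf e(nw)\,\theta(m+nb)$, where $w=\alpha_1+b\cdot\beta'$. The function $u\mapsto\mathbf e(\beta'\cdot u)\,\theta(m+u)$ is odd, so $a_{-n}=-a_n$. By (3), the equation $\partial_wF=0$ becomes
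$$\sum_{n\ge1}n\,\mathbf e(n^2t/2)\,a_n=0.$$
Divide by $\mathbf e(t/2)$ and pass to the limit. This gives $\theta(m+b)=0$. By induction, these triples also lie in a subset of codimension $h+1=g$.

But every component of the nonempty set $\overline Z\cap\partial_g$ has codimension $\operatorname{codim}Z\le g-1$ in $\partial_g$. This contradiction proves the theorem. ∎
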